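\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fw}{\mathfrak w}
\newcommand{\run}{\mathrm{run}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
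\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\av}{av}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Extended states in 3D with white noise potential]{Extended states of the Anderson Hamiltonian in 3D with white noise potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson Hamiltonian $H=-\Delta+\xi$ on $L^2(\R^3)$, where $\xi$ is spatial white noise. This operator generates the three-dimensional parabolic Anderson model. We prove that there is a deterministic energy $E_*$ such that, almost surely, the absolutely continuous spectrum of $H$ contains $[E_*,\infty)$. Thus $H$ has extended states and, unlike its one-dimensional counterpart, it has no basis of localized eigenfunctions. The main tools are a local ground state transform, a multiscale exchange of noise for damping, and a Gaussian small ball estimate showing that a rare region of the potential cannot resonate without radiating.

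\medskip
\noindent{\it Keywords:} Anderson Hamiltonian, white noise, parabolic Anderson model, delocalization, absolutely continuous spectrum.

\noindent{\it AMS 2020 subject classification:} Primary 60H25; Secondary 35J10, 60H17, 82B44.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\xi$ be white noise on $\R^d$. The parabolic Anderson model (PAM) is the equation $\partial_tu=-Hu$, where
\begin{equation}\label{eq:H}
H=-\Delta+\xi
\end{equation}
is the Anderson Hamiltonian. (The normalization $\frac12\Delta+\xi$ differs from $-H$ by a dilation, a constant factor and the sign of $\xi$.) It is the basic continuum version of Anderson's model \cite{And58} of an electron in a disordered solid. For $d=2,3$ the operator needs renormalization. It was constructed on bounded domains in \cite{AC15,Lab19,GUZ20,MvZ}. Hsu and Labb\'e \cite{HL26} constructed it on the whole space and showed that its spectrum is $\R$.

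The large-scale results on this model in $d=2,3$ mostly concern the extreme eigenvalues in a large box. Their asymptotics were found in \cite{CvZ21,HL23}, and they govern the growth of the PAM \cite{KPvZ22}. Ghosal and Yi \cite{GY23} used them to prove that the peaks of the PAM are macroscopically multifractal. The picture which motivates these works is Anderson localization: the semigroup is expanded in eigenfunctions, and each eigenfunction lives on a small island. Behind it stands the question of the spectral type of $H$. Is $L^2(\R^d)$ spanned by localized eigenfunctions? For $d=1$ it is, as Dumaz and Labb\'e proved \cite{DL24}. For $d=3$ the scaling theory of localization \cite{AALR79} predicts that it is not, and that the states of high energy are extended. We prove that such states exist.

\begin{theorem}[\bf Extended states in 3D]\label{thm:main}
Let $d=3$. There is a deterministic $E_*<\infty$ such that the following holds almost surely. For Lebesgue almost every $E\ge E_*$ there is a cube $Q$ with
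\[
0<\lim_{\eta\downarrow0}\Im\big\langle \1_Q,(H-E-i\eta)^{-1}\1_Q\big\rangle<\infty .
\]
In particular $[E_*,\infty)\subset\sigma_{\rm ac}(H)$.
\end{theorem}

By dilation the same holds for $-\Delta+g\xi$ with any $g\neq0$, so the disorder need not be weak.

\begin{corollary}[\bf Transport to infinity]\label{cor:escape}
Almost surely, the eigenfunctions of $H$ do not span $L^2(\R^3)$. Every open interval in $[E_*,\infty)$ contains the spectral support of some $\varphi\ne0$ such that $\|\1_Ke^{-itH}\varphi\|\to0$ as $t\to\infty$, for every bounded set $K$.
\end{corollary}

We do not prove that the spectrum above $E_*$ is \emph{purely} absolutely continuous, and we do not locate the mobility edge.

For a long time, absolutely continuous spectrum for stationary disorder was known only on tree-like graphs \cite{Kle98}. In Euclidean space, diffusion was established up to times that are powers of the inverse coupling \cite{ESY08,BDH25}, and delocalization was proved for random band matrices of large band width \cite{YY25,DYYY25}. The closest work to ours is a recent preprint of OpenAI \cite{OAI26}. It presents a proof of purely absolutely continuous spectrum in an interval for the model on $\Z^d$, $d\ge3$, with a weak, uniformly distributed potential. To our knowledge there is no earlier result of this type for white noise.

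We use no theorem from \cite{OAI26}, but we owe to it the overall scheme. That includes the replacement of unrevealed disorder by a damping which is frozen and then reset, and the three quantities monitored in (G2)--(G4) below; related quantities appear in \cite{BDH25}. It also includes the trials on tiles with pending regions, the distance which ignores undamped regions, and the use of the rank of a spectral projection in the last step. On the lattice the potential is bounded and each random variable is a perturbation of rank one. White noise is not a function, and no local change of it has finite rank. Sections~\ref{sec:form}--\ref{sec:initial} and the defect removal of Section~\ref{sec:defect} address these two difficulties. The latter rests on a different mechanism from its lattice counterpart.

\subsection{Proof ideas}
After a dilation we study $H_\lambda=-\Delta+\lambda\xi$ at an energy $E\in[1,2]$, with $\lambda$ small.

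\textbf{Step 1.} We split the noise into a rough background and an independent \emph{reserve}, which is a sum of Gaussian multiples of indicators of small cubes of all dyadic sizes. A ground state transform turns the Laplacian plus background into a divergence form operator with bounded coefficients (Section~\ref{sec:form}). If the reserve is replaced by its complex self-energy, the resulting damped operator is close to a free one (Section~\ref{sec:initial}). Near an undamped region we keep only the cubes of a Whitney decomposition. This makes the damping coercive on solutions, uniformly up to the boundary (Section~\ref{sec:states}).

\textbf{Step 2.} We insert half of the remaining reserve and remove half of the damping (Section~\ref{sec:sweep}). The Green function $G$ is then almost a martingale. The kernel $|G|^2$ defines a Dirichlet form, which evolves in the mean by adding resistors in series. Its fluctuations are controlled by an operator martingale inequality, much as in the analysis of randomized Gaussian elimination in \cite{KS16}. The three-dimensional Sobolev inequality then shows that the rows of $G$ spread out, so the errors decrease geometrically. On the rare tiles where this fails we use artificial noise.

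\textbf{Step 3.} The true noise is restored on such a tile much later, when the tile is tiny on the current scale (Section~\ref{sec:defect}). It may contain arbitrarily sharp resonances. The waves it can emit lie close to a space of small dimension, and each of them crosses many shells of fresh noise. With overwhelming probability these shells force \emph{all} such waves to radiate. Conservation of flux then bounds the effect of the tile on distant points. A recursion shows that most tiles are restored quickly (Section~\ref{sec:multi}).

\textbf{Step 4.} We reach the true operator with an arbitrarily small damping and with $\Im G(x,x)$ still bounded below on most of space. This is compared with the true resolvent in Section~\ref{sec:proof}.

\subsection{Conventions}
Let $a\in[\lambda^{1/20},2\lambda^{1/20})$ be a power of two and let $\alpha>0$ be a universal De Giorgi--Nash exponent. The other parameters are fixed in this order: $\kappa\le1/100$ small (Section~\ref{sec:initial}); $\gamma=\kappa/2000$; $M$ large (Section~\ref{sec:defect}); $K=5\cdot11^3M$; $\delta$ small; and finally $\lambda$ small. Constants implicit in $\lesssim$ and $O(\cdot)$ do not depend on $\delta$, $\lambda$, $E\in[1,2]$ or the damping level $\tau\le2\lambda^2$. An event is \emph{overwhelming} if, for each $k$, its probability is at least $1-\tau^k$ once $\lambda$ is small, uniformly in all other data. In Sections~\ref{sec:form} and \ref{sec:initial} we take $\tau\asymp\lambda^2$. Unit cubes are those of the grid $\Z^3$, and $\av_S$ is the average over $S$.

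\section{The Anderson Hamiltonian in divergence form}\label{sec:form}

We use three known facts. Let $\xi_\epsilon$ be the mollification of $\xi$ by a smooth, even, compactly supported kernel, and let $c_\epsilon(\lambda)=\lambda^2c_1/\epsilon+\lambda^4c_2\log(1/\epsilon)$ be the usual counterterm.

\begin{enumerate}
\item[(K1)] The operators $-\Delta+\lambda\xi_\epsilon+c_\epsilon(\lambda)$ converge in probability, in the strong resolvent sense, to a self-adjoint operator $H_\lambda$ \cite{HL26}. We set $H=H_1$. By dilation, $H$ is unitarily equivalent in law to $\lambda^{-4}H_\lambda+c_2\log\lambda^{-2}$.
\item[(K2)] With Dirichlet conditions on a cube $\Lambda$ they converge in the norm resolvent sense. The number of eigenvalues of the limit below a fixed level, divided by $|\Lambda|$, is almost surely bounded as $\Lambda\uparrow\R^3$ \cite{MvZ}.
\item[(K3)] On a fixed torus, for bounded $h$, the solutions of $\partial_tu=\Delta u-(\lambda\xi_\epsilon+c_\epsilon(\lambda)+h)u$, $u(0)=1$, converge in probability in $C([0,1],C^{1/5})$. The limit $u$ solves a linear fixed point problem in a regularity structure whose model has all moments \cite{Hai14,HL18,Lab19}. Its Neumann series therefore gives a random variable $\mathfrak M\ge1$, with all moments finite, such that
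\[
\sup_{t\le1}\Big\|u(t)-1+\int_0^te^{s\Delta}(\lambda\xi+h)\,ds\Big\|_{C^{1/5}}\le \mathfrak M^2(\lambda+\|h\|_\infty)^2
\qquad\text{if }\ \mathfrak M(\lambda+\|h\|_\infty)\le1.
\]
\end{enumerate}

A \emph{cell} of generation $j\ge0$ is a cube $Q$ of the grid $a2^{-j}\Z^3$. Its weight is $\pi_Q=\pi_j=\frac{31}{32}32^{-j}$, so that $\sum_j\pi_j=1$. Let $\Pi_j$ average over the cells of generation $j$. Take independent white noises $\xi_j$ and independent Brownian motions $\beta_Q$, and put
\[
\xi'=\sum_j\sqrt{\pi_j}\,\xi_j,\qquad Z'=\sum_j\sqrt{\pi_j}\,\Pi_j\xi_j,\qquad \xi^{\rm bg}=\xi'-Z',\qquad
Z_t=\sum_Q\Big(\frac{\pi_Q}{|Q|}\Big)^{1/2}\beta_Q(t)\1_Q .
\]
The background $\xi^{\rm bg}$ is independent of $Z'$, and $Z_{\lambda^2}$ has the law of $\lambda Z'$. We may therefore realize the noise as $\lambda\xi=\lambda\xi^{\rm bg}+Z_{\lambda^2}$. We call $Z$ the reserve.

Given real functions $\psi>0$, $F$ (a vector field), $B$ and $V$, we write $\tilde w=w/\psi$ and consider the symmetric form
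\begin{equation}\label{eq:form}
\mathfrak h(w,w')=\int\psi^2\nabla\tilde w\cdot\nabla\tilde w'+F\cdot\nabla(\tilde w\tilde w')+(B+\psi^2V)\tilde w\tilde w' .
\end{equation}
Sobolev norms of $w$ always mean those of $\tilde w$, and $H^{-1}$ is the corresponding dual space.

\begin{proposition}\label{prop:gauge}
There are $\Z^3$-stationary random fields $\psi^{\pm1},F,B\in L^\infty_{\rm loc}$, whose values on a unit cube depend only on the noises $\xi_j$ within distance $20$, with the following properties.
\begin{enumerate}
\item[(i)] On a given unit cube, with overwhelming probability,
\begin{equation}\label{eq:small}
|\psi^2-1|+|F|+|B|\le\lambda a^{1/6}.
\end{equation}
\item[(ii)] Take $V=Z_{\lambda^2}$. If $w=(H_\lambda-z)^{-1}f$, then $w\in H^1_{\rm loc}$ and $\mathfrak h(w,w')=\int(f+zw)w'$ for compactly supported $w'\in H^1$. The Dirichlet operator on $\Lambda$ is the operator of $\mathfrak h$ on $\psi H^1_0(\Lambda)$.
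\end{enumerate}
\end{proposition}

\begin{proof}
For $n\in\Z^3$, periodize $\xi'$ and $Z'$ from $n+[-4,4)^3$. Let $u_n$ be given by (K3) for the noise $\xi'$ and $h=-\lambda Z'$. Fix a probability density $\zeta\in C_c^\infty(0,1)$. Rescale it to the largest interval $[0,2^{-k}]$, $k\ge0$, on which $u_n\ge\frac12$, and set
\[
\psi_n=\int\zeta(t)u_n(t)\,dt,\qquad U_n=\psi_n^{-1}\int\zeta'(t)u_n(t)\,dt .
\]
When $\xi'$ is mollified, the potential $\lambda\xi'_\epsilon+c_\epsilon(\lambda)-\lambda Z'$ equals $U_n+\Delta\psi_n/\psi_n$ on $n+[-3,3]^3$.

The covariance of $\xi^{\rm bg}$ is at most $1-\Pi_0$. Hence $\Var\langle\xi^{\rm bg},\varphi\rangle\lesssim\min(\|\varphi\|_2^2,a^2\|\nabla\varphi\|_2^2)$. Testing against wavelets shows that $a^{-1/4}\|\xi^{\rm bg}\|_{C^{-9/5}}$ has bounded moments. With overwhelming probability we also have $\|Z'\|_\infty\le a^{-2}$ and $\mathfrak M\le a^{-1}$. So by (K3), with overwhelming probability, $\psi_n-1$ and $U_n$ are $O(\lambda a^{1/5})$ in $C^{1/5}$.

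The quotient $q=\psi_m/\psi_n$ solves $-\operatorname{div}(\psi_n^2\nabla q)=\psi_n^2(U_m-U_n)q$ on the overlap of the two cubes. By the Schauder estimate \cite[Theorem 8.32]{GT}, $\nabla q$ is H\"older continuous. It is $O(\lambda a^{1/5})$ on the above events. Take a smooth periodic partition of unity $(\chi_n)$ with $\chi_n$ supported in $n+[-1,1]^3$, and define
\[
\log\psi=\sum_n\chi_n\log\psi_n,\qquad h_n=\log(\psi/\psi_n),\qquad F=\psi^2\sum_n\chi_n\nabla h_n,
\]
\[
B=\psi^2\sum_n\big(\chi_n(U_n+|\nabla h_n|^2)+\nabla\chi_n\cdot\nabla h_n\big).
\]
This gives (i). For mollified noise we have $\Delta\psi/\psi-\Delta\psi_n/\psi_n=\psi^{-2}\operatorname{div}(\psi^2\nabla h_n)-|\nabla h_n|^2$. An integration by parts then identifies \eqref{eq:form} with the form of $-\Delta+\lambda\xi_\epsilon+c_\epsilon(\lambda)$, where $V=\lambda Z'+(Z_{\lambda^2}-\lambda Z')_\epsilon$. Along a subsequence, $\psi,F,B$ converge locally uniformly, and $V$ converges to $Z_{\lambda^2}$ almost everywhere and locally boundedly. Now (ii) follows from (K1), (K2) and Caccioppoli's inequality.
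\end{proof}

\section{Damped operators and their Green functions}\label{sec:states}

Fix $E\in[1,2]$ and put $p=\sqrt E/4\pi$.

\subsection{States}
\begin{definition}
A \emph{state at level $\tau$} consists of the following data.
\begin{enumerate}
\item A finite union $\sH$ of closed unit cubes, the \emph{holes}. We put $\Omega=\R^3\setminus\sH$ and $\varrho(x)=\min(1,\dist(x,\sH))$. A cell of generation $j$ is \emph{active} if $\dist(Q,\sH)\ge2^{-j}$.
\item Bounded coefficients $\psi^{\pm1},F,B,V$, which satisfy \eqref{eq:small} and $|V|\le1$ on $\Omega$.
\item Numbers $\tau_Q\in[\tau/2,\tau]$ for the active cells, depending only on the unit cube containing $Q$. They define the covariance $\cC(x,y)=\sum_{Q\text{ active}}\tau_Q\pi_Q|Q|^{-1}\1_Q(x)\1_Q(y)$.
\item A symmetric complex kernel $r(x,y)$ on $\supp\cC$.
\end{enumerate}
Its operator is $\sL=\mathfrak h-E-\cC\circ r:H^1\to H^{-1}$. Here $\cC\circ r$ is the integral operator with kernel $\cC(x,y)r(x,y)$. The \emph{damping} is $\Gamma=\cC\circ\Im r$. If $\sL$ is invertible, $G(x,y)=G(y,x)$ denotes the kernel of $\sL^{-1}$ on $\Omega\times\Omega$.
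\end{definition}

Let $X$ be the \emph{disjoint} union of the active cells, with the measure $\nu$ equal to $\tau_Q\pi_Q\,dx$ on $Q$. Functions and kernels on $\Omega$ are pulled back to $X$. The image of $\nu$ on $\Omega$ has density comparable to $\tau\varrho^5$. We write $\|\cdot\|_{k,\nu}$ for the norm of $L^k(\nu)$ and $\|\cdot\|_\nu=\|\cdot\|_{2,\nu}$. We write $G_\nu$ for the operator with kernel $G$ on $L^2(\nu)$. By Jensen's inequality, $|\langle w,(\cC\circ Y)w'\rangle|\le\sup|Y|\,\|w\|_\nu\|w'\|_\nu$.

Let $d(x,y)$ be the distance in which a path is charged only for its length outside the $20$-neighborhood of $\sH$. A unit cube is \emph{interior} if it is at distance at least $10$ from $\sH$. A \emph{cutoff} is a piecewise linear function $\chi$ of $d(\cdot,S)$, for some bounded set $S$, which passes between $0$ and $1$ on one or two intervals of length one. Its \emph{shell} $S(\chi)$ is the $3$-neighborhood of $\supp\nabla\chi$. The shell is covered by interior cubes.

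With a fixed large constant $C_0$, a state is \emph{regular} if:
\begin{enumerate}
\item[(R1)] $|r(x,y)|\le C_0|x-y|^{-1}$ and $|\Im r-p|\le\delta$;
\item[(R2)] $d(x,y)\ge\frac12|x-y|-h$, for some $1\le h\le\tau^{-\gamma}$;
\item[(R3)] $\sL$ is invertible, $|G(x,y)|\le C_0(1+|x-y|^{-1})$ on $\Omega\times\Omega$, and $|\Im G(x,y)-p|\le\delta$ if $|x-y|\le2a$.
\end{enumerate}

Under (R1), $\cC\circ r$ has norm $O(\tau/a)$ on $L^2$ and acts within cells. Treating it as a source, the estimates of De Giorgi--Nash \cite[Chapter 8]{GT} and Caccioppoli give the following. If $\sL w=f$ in the ball $N=B(x,s)$, with $\varrho(x)/20\le s\le\varrho(x)/2$, then
\begin{equation}\label{eq:DG}
\sup_{N/2}|\tilde w|+s^\alpha[\tilde w]_{C^\alpha(N/2)}+s(\av_{N/2}|\nabla\tilde w|^2)^{1/2}\lesssim(\av_N|w|^2)^{1/2}+s^2(\av_N|f|^2)^{1/2}.
\end{equation}
An active cell $Q$ containing $x$ has side at most $a\varrho(x)$. So, with $N_Q=B(x,\varrho(x)/2)$ and $x$ the center of $Q$, the oscillation of $w$ on $Q$ is at most $O(a^\alpha+\lambda)\le\delta$ times the right side of \eqref{eq:DG}. We also obtain, for a cutoff $\chi$,
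\begin{equation}\label{eq:comm}
\sL(\chi w)=\chi\sL w+b_\chi(w),\qquad\|b_\chi(w)\|_{H^{-1}}\lesssim\|w\|_{L^2(S(\chi))}+\|\sL w\|_{L^2(S(\chi))} .
\end{equation}
The term $b_\chi(w)$ is supported within distance one of $\supp\nabla\chi$, and the estimate holds with the $2$-neighborhood in place of the shell. When $b_\chi(w)$ is paired with another solution, we bound the latter by \eqref{eq:DG}.

\begin{lemma}\label{lem:basic}
Assume (R1).
\begin{enumerate}
\item[(a)] If $\sL w=f$ in $\Omega$, then $\big|\langle w,\Gamma w\rangle-p\|w\|_\nu^2\big|\lesssim\delta\|w\|_\nu^2+\tau\|f\|^2_{L^2(\Omega)}$.
\item[(b)] $\sL$ is Fredholm of index zero and its null vectors vanish on $\Omega$. So invertibility is not affected by changes of $V$, $r$, $\tau_Q$ in $\Omega$. If $\sL$ is invertible, then $\|G_\nu\|\lesssim1$.
\end{enumerate}
For a regular state we also have:
\begin{enumerate}
\item[(c)] $\int|G(x,y)|^2d\nu(y)=1+O(\delta)$ for all $x\in\Omega$.
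\item[(d)] Let $x\in\Omega$ and $N=B(x,30h)$. If $\sL w=f$ in $N$, with $f\in L^2(N)$ vanishing on $\sH$, then $|w(x)|\lesssim h^{3/2}(\|w\|_{L^2(N')}+\|f\|_{L^2(N)})$, where $N'$ is the union of the interior cubes in $N$.
\item[(e)] $|G(x,y)|\le\tau^{-C}e^{-c\tau|x-y|}$ for $|x-y|\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (R1), $\langle w,\Gamma w\rangle=\sum_Q\nu(Q)\big(p|\av_Qw|^2+O(\delta)\av_Q|w|^2\big)$. Bound the variance of $w$ on $Q$ by \eqref{eq:DG}. The density $\tau\varrho^5$ varies by a bounded factor on $N_Q$, so $\sum_Q\nu(Q)\av_{N_Q}|w|^2\lesssim\|w\|_\nu^2$.

(b) We have $-\Im\langle w,\sL w\rangle=\langle w,\Gamma w\rangle$. Away from $\sH$, Poincar\'e's inequality on cells bounds this below by $c\tau(\|w\|_2^2-C(a^2+\lambda^2)\|w\|_{H^1}^2)$. With G\aa rding's inequality, $\|w\|_{H^1}$ is then controlled by $\|\sL w\|_{H^{-1}}$ and the $L^2$ norm of $w$ on a large ball. Since $\sL$ equals its transpose, it is Fredholm of index zero. The other claims follow from (a), applied with $f=0$ and with $f=\varphi\,\nu$, $\varphi\in L^2(\nu)$.

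(c) Use the Ward identity $\Im G=G\Gamma G^*$ at the point $(x,x)$. The cells within distance $2$ of $x$ contribute $O(\tau)$ by (R3). On the others argue as in (a).

(d) Take the cutoff $\chi$ which passes from $1$ to $0$ where $d(x,\cdot)\in[10,11]$. Then $w(x)=G(\chi f+b_\chi(w))(x)$. Use \eqref{eq:comm}, (R2) and (R3).

(e) We use the Combes--Thomas argument. Let $\phi=c\tau\min(d(\cdot,y),n)$. Test $\sL w=f$ against $e^{2\phi}\bar w$ and take imaginary parts. The gradient of $\phi$ vanishes near $\sH$, so Caccioppoli's inequality bounds the term coming from $\mathfrak h$ by $O(c)(\|e^\phi w\|_\nu^2+\tau\|e^\phi f\|_2^2)$. The commutator of $e^\phi$ with $\cC\circ r$ is smaller, because $|x-y||r(x,y)|\le C_0$. The proof of (a) applies with the weight $e^\phi$. For small $c$ we get $\|e^\phi G_\nu e^{-\phi}\|\lesssim1$, uniformly in $n$. Now apply (d) and \eqref{eq:DG} in each variable.
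\end{proof}

We call a term \emph{negligible} if it is bounded by $e^{-\tau^{-1/4}}$ times a factor decaying at rate $\tau^2$ in the distances between its spatial arguments. By (e), this applies to any term containing a Green function between points at distance at least $\tau^{-3/2}$. Negligible terms contribute $O(\tau^{100})$ to all the norms below. (In a Dirichlet form, write $v_x-v_y$ as a sum along a lattice path.) We drop them without further comment.

\subsection{Good states}
Let $\tau_0\asymp\lambda^2$ be the initial level. The letter $v$ will denote a finitely supported real function on the set of unit cubes, and $\cD(v)=\sum_{c\sim c'}(v_c-v_{c'})^2$ is its nearest-neighbor energy. We write $[f,Y]$ for the kernel $(f_x-f_y)Y(x,y)$, and Hilbert--Schmidt norms refer to $L^2(\nu)$. For real $f\in L^2(\nu)$ put
\[
\cE(f)=\tfrac12\|[f,G]\|_\HS^2,\qquad \cW(f)=\inf_v\big\{\|f-v\|_\nu^2+\sigma_-\cD(v)\big\},\qquad
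\sigma_\pm=\tau_0^{-1}\big(\delta(\tau/\tau_0)^{2\sqrt\delta}\big)^{\mp1}.
\]
Note that $\sigma_+/\sigma_-\le\tau^{-5\sqrt\delta}$. For an interior cube $c$ and a kernel $Y$ let $Y_c(u)=\|Y(\cdot,u)\|_{L^2(c)}$. Finally, let $T$ be the operator $Y\mapsto G(\cC\circ Y)G$ on $L^2(\cC(x,y)\,dx\,dy)$.

\begin{definition}
A regular state with $\tau_Q\equiv\tau$ is \emph{good} if:
\begin{enumerate}
\item[(G1)] $r=G$ on $\supp\cC$;
\item[(G2)] $\|G_c\|_{4,\nu}\le\tau^\kappa$ for all interior cubes $c$;
\item[(G3)] $\|T\|\le\tau^{\kappa/2}$;
\item[(G4)] $\cE(f)\ge(1-\sqrt\delta)\cW(f)$ and $\cE(v)\le\sigma_+\cD(v)$ for all $f$ and $v$.
\end{enumerate}
It is good \emph{with margin} if (G2) and (G3) hold with an extra factor $0.9$, and (G4) holds with $1-0.8\sqrt\delta$ and $(1-\sqrt\delta)\sigma_+$ in place of $1-\sqrt\delta$ and $\sigma_+$.
\end{definition}

The initial state will satisfy (R1) and (R3) with $C_0/2$ and $\delta/2$. All later changes of $r$, $G$ and $V$ on the surviving part of $\Omega$ will have supremum norms whose sum tends to zero with $\lambda$. So (R1), (R3) and $|V|\le1$ will persist, and we do not check them again.

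\begin{lemma}\label{lem:spread}
Suppose that a regular state satisfies $\|G_c\|_{4,\nu}\le2\tau^\kappa$ for all interior $c$, and put $\vartheta=\tau^{1.9\kappa}$. Then, for $x\in\Omega$,
\begin{align}
\int|G(x,u)|^2|\Phi(u)|^2d\nu(u)&\lesssim\vartheta\big(\|\Phi\|_\nu^2+\sup|\Phi|^2\big),\label{eq:spread0}\\
\int|G(x,u)|^2|G_\nu\Phi(u)|^2d\nu(u)&\lesssim\vartheta\|\Phi\|_\nu^2.\label{eq:spread}
\end{align}
Moreover, in any state,
\begin{equation}\label{eq:sob}
|\langle f,v\rangle_\nu|^2\lesssim\tau^{1/4}\big(\|f\|_{1,\nu}^2+\|f\|_\nu^2\big)\,\sigma_-\cD(v).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(d), the integral of $|G(x,\cdot)|^4$ outside $B(x,31h)$ is $O(h^{12}\tau^{4\kappa})$. The integral of $|G(x,\cdot)|^2$ inside is $O(\tau h^3)$. Hence $\int(|G(x,u)|^2-\vartheta)_+d\nu(u)\lesssim\vartheta$, which gives \eqref{eq:spread0}. By parts (b) and (c) of that lemma, $\|G_\nu\Phi\|_\nu+\sup|G_\nu\Phi|\lesssim\|\Phi\|_\nu$. This gives \eqref{eq:spread}.

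For \eqref{eq:sob}, put $\hat f_c=\int_cf\,d\nu$. Then $\|\hat f\|_{\ell^1}\le\|f\|_{1,\nu}$ and $\|\hat f\|_{\ell^2}^2\le\tau\|f\|_\nu^2$. So $\|\hat f\|_{\ell^{6/5}}^2\lesssim\tau^{1/3}(\|f\|_{1,\nu}^2+\|f\|_\nu^2)$. Use the Sobolev inequality $\|v\|_{\ell^6}^2\lesssim\cD(v)$ and $\sigma_-\ge\tau^{1/12}$.
\end{proof}

\begin{lemma}\label{lem:pert}
Consider a regular state with $\cE(v)\le2\sigma_+\cD(v)$.
\begin{enumerate}
\item[(a)] Add to $G$ a symmetric kernel $Y$ with $\sup|Y|\le\epsilon_1\le1$, $\sup_x\|Y(x,\cdot)\|_\nu\le\epsilon_2\le1$ and $\|[v,Y]\|_\HS^2\le\epsilon_3^2\sigma_-\cD(v)$. Then $\|G_c\|_{4,\nu}$ changes by $O(\sqrt{\epsilon_1\epsilon_2})$, $T$ changes by $O(\epsilon_2)$, and $\sqrt{\cE}$ changes by $O(\epsilon_2+\epsilon_3)\sqrt{\cW}$.
\item[(b)] Add to $r$ a symmetric kernel $s$ with $|s(x,y)|\le\fd(x)\fd(y)$, where $\epsilon=\sup\fd$ is small. Put $\mu=\sup_x\|\fd\,G(x,\cdot)\|_\nu\lesssim\epsilon$. Then the change of $G$ satisfies (a) with $\epsilon_1\lesssim\mu^2$, $\epsilon_2\lesssim\mu\epsilon$ and $\epsilon_3\lesssim\epsilon^2(\sigma_+/\sigma_-)^{1/2}$.
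\item[(c)] (Reset.) Suppose that $\|T\|\le2\tau^{\kappa/2}$ and $|G-r|\lesssim\tau^{3\kappa/2}$ on $\supp\cC$. Then (G1) can be achieved by adding to $r$ a kernel $s$ with $\sup|s|\lesssim\tau^{3\kappa/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim is H\"older's inequality and the second is Schur's test. For the third, write $f=f^\circ+v$ and use $\|[f^\circ,Y]\|_\HS\le2\epsilon_2\|f^\circ\|_\nu$.

(b) On $L^2(\nu)$ the kernel $s$ acts as the operator $\hat s\varphi(x)=\av_{y\in Q}s(x,y)\varphi(y)$, $x\in Q$. It has the form $\fd\,\hat s'\fd$ with $\|\hat s'\|\le1$, and it commutes with $v$. The new Green function is $G_\nu(1-\hat sG_\nu)^{-1}$. Expand it in a Neumann series.

(c) We must solve $(1-T)s=G-r+N(s)$. The remainder $N$ is quadratic, and its Lipschitz constant in the supremum norm is $O(\sup|s|)$. So it suffices to bound $(1-T)^{-1}$ on $L^\infty$. By Lemma~\ref{lem:basic}(c) and (R3), $T$ is bounded from $L^\infty$ to $L^\infty$ and from $L^2$ to $L^\infty$. The value of $T^kY$ at a point depends only on $Y$ within distance $k\tau^{-2}$, up to a negligible term. The $L^2$ norm of that part of $Y$ is $O(\tau^{-5/2})\sup|Y|$. Hence $\|T^k\|_{\infty\to\infty}\lesssim\tau^{(k-1)\kappa/2-5/2}+\tau^{100}\le\frac12$ for a fixed $k>1+6/\kappa$.
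\end{proof}

By (a) and (b), a reset changes $\sup|G|$, $\|G_c\|_{4,\nu}$ and $T$ by $O(\tau^{3\kappa/2})$, and it changes $\sqrt\cE$ by $O(\tau^\kappa)\sqrt\cW$.

\section{The initial state}\label{sec:initial}

Partition $\R^3$ into lattice cubes of integer side $D_0\asymp\tau_0^{-3}$, called blocks.

\begin{proposition}\label{prop:initial}
Let $\kappa$ be small enough. For each block there is an overwhelming event, depending on the noises $\xi_j$ within distance $20$ of it, on which we call the block \emph{sound}. For any set of blocks containing all the unsound ones, there is a good state at level $\tau_0$, with $\sH=\emptyset$ and $V=0$, whose coefficients are those of Proposition~\ref{prop:gauge} outside these blocks.
\end{proposition}

\begin{proof}
\emph{Comparison with a free operator.} Truncate $(\psi^2-1,F,B)$ to zero on the unit cubes where \eqref{eq:small} fails. The expectations of the truncated fields are $\Z^3$-periodic. We use these expectations as coefficients on the exceptional blocks. Let $\bar A-1$ and $\bar B$ be the spatial averages of the first and the third. Start with $r^0(x,y)=e^{i\sqrt E|x-y|}/4\pi|x-y|$, and let $s_0$ be the spatial average of $\int\cC(x,y)r^0(x,y)\,dy$. Then $|s_0|\lesssim\tau_0/a$ and $\Im s_0=\tau_0p(1+O(a))$.

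Acting on $\tilde w$, the operator $\sL$ becomes $L_0+\cV$, where $L_0=-\bar A(\Delta+E)+\bar B-s_0$ and $\|\cV\|_{H^1\to H^{-1}}\lesssim\lambda a^{1/6}$. The kernel of $L_0^{-1}$ is
\[
g_0(x,y)=\frac{e^{ik|x-y|}}{4\pi\bar A|x-y|},\qquad k=\sqrt E+O(\lambda),\qquad\Im k=\frac{\tau_0}{8\pi}(1+O(a)).
\]
Let $J=|L_0|^{-1/2}=J_{\rm lo}+J_{\rm hi}$, where $J_{\rm lo}$ is the part with momenta of modulus at most $3$. As maps from $L^2$, we have $\|J_{\rm lo}\|_{H^1}\lesssim\lambda^{-1}$, $\|J_{\rm hi}\|_{H^1}\lesssim1$, and $\|J\|^2_{H^1(c)}\lesssim\log(1/\lambda)$ for each unit cube $c$. We claim that
\begin{equation}\label{eq:JVJ}
\|J\cV J\|\lesssim a^{1/7}.
\end{equation}
The terms containing $J_{\rm hi}$ are $O(a^{1/6})$, so only $J_{\rm lo}\cV J_{\rm lo}$ matters. Up to an operator of norm $O(\lambda\tau_0/a)$ on $L^2$, which is harmless, $\cV$ is a periodic operator plus a sum of centered forms $\cV_c$ on the unit cubes of the non-exceptional blocks. No two low momenta are congruent modulo $2\pi\Z^3$. So between low momenta the periodic part is a Fourier multiplier, and this multiplier is $O(\tau_0a)$ by the choice of $\bar A,\bar B,s_0$. It contributes $O(a)$ to \eqref{eq:JVJ}.

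The operators $Y_c=J_{\rm lo}\cV_cJ_{\rm lo}$ are centered and have a finite range of dependence. They satisfy $\|Y_c\|_\HS\le1$ and $\|\sum_cY_c^*Y_c\|\lesssim a^{1/3}\log(1/\lambda)$, and likewise for the adjoints. Split them into boundedly many independent families and apply Lemma~\ref{lem:mart}. With overwhelming probability, their sum over a block has norm at most $a^{1/7}$. We call the block sound if this holds and no cube in it was truncated.

To add up the blocks, take smooth functions $\chi_i$ equal to one on the $i$-th block, with bounded overlap and derivatives $O(\lambda^2)$. The map $u\mapsto(\chi_iu)_i$ is bounded for the norms $\|u\|_2$ and $\|L_0u\|_2$. By interpolation it is bounded for $\|J^{-1}u\|_2$. Summing the form bounds over the blocks gives \eqref{eq:JVJ}.

\emph{Kernel estimates.} Let $g$ be the kernel of $(L_0+\cV)^{-1}$, so that $G=\psi g\psi$. By \eqref{eq:JVJ}, $g-g_0=JYJ$ with $\|Y\|\lesssim a^{1/7}$. Hence $\|\1_c(g-g_0)\1_{c'}\|\le a^{1/8}$ and $\|\1_c(g-g_0)\|\le a^{1/8}\lambda^{-1}$. Interpolate these bounds with the H\"older estimate \eqref{eq:DG} for $g$ and $g_0$. For some universal $c>0$ we get
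\begin{equation}\label{eq:init}
\sup_x\|(G-g_0)(x,\cdot)\|_\nu\le\lambda^c,\qquad\sup_{|x-y|\ge1/4}|G-g_0|\le\lambda^c.
\end{equation}
Near the diagonal, subtract from $g$ and $g_0$ the Dirichlet Green functions $g^D$ and $g_0^D$, in a ball of radius one, of $\mathfrak h-E$ and $-\bar A\Delta-E$. These are real and coercive, and $\|g^D-g_0^D\|_{L^2\to L^2}\lesssim\lambda$. Both are $O(|x-y|^{-1})$, by their $L^{6/5}\to L^6$ bound and the local maximum principle. By \eqref{eq:DG} the two remainders are H\"older continuous in both variables, so they differ by $O(\lambda^c)$ uniformly. This proves (R3) with room to spare. It also shows that
\[
\|\cC\circ(G-r^0)\|_{L^2\to L^2}\lesssim\tau_0(\lambda^c+\lambda a^{-3}).
\]
Now replace $r^0$ by this $G$. Then \eqref{eq:JVJ} still holds with a smaller power of $\lambda$, and so do all the estimates above. By the resolvent identity and \eqref{eq:init}, $G$ changes by $O(\lambda^c)$ uniformly. So, after decreasing $c$, we have a regular state which satisfies \eqref{eq:init} and $|G-r|\le\lambda^c$.

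\emph{Verification of (G2)--(G4).} By \eqref{eq:init}, $\|G_c\|_{4,\nu}\lesssim\tau_0^{1/4}+\lambda^c$. For $T$, Schur's test allows us to replace $G$ by $g_0$. It then allows us to replace $g_0(x,u)g_0(u',y)$ by $g_0(x,u)^2\1_{|x-u|\ge1}$ when $(x,y)$ and $(u,u')$ lie in $\supp\cC$. The total error is $O(\lambda^c+a)$. The last kernel oscillates like $e^{2ik|x-u|}$, and its Fourier transform is $O(\log(1/\lambda))$. So $\|T\|\lesssim\lambda^c+a$.

The Dirichlet form of $g_0$ has, with respect to $\nu$, the symbol $(1+O(a))(1-\arctan(s)/s)$, where $s$ is the modulus of the momentum divided by $2\Im k$. (On functions whose average over generations vanishes at each point, it acts as $1+O(a)$.) This symbol is at least $(1-\frac14\sqrt\delta)(1+C/(\sqrt\delta s^2))^{-1}$. The form is therefore at least $1-\frac14\sqrt\delta$ times the infimum of $\|f-u\|_\nu^2+c\sqrt\delta\,\tau_0^{-1}\|\nabla u\|_2^2$ over $u\in H^1(\R^3)$. Replacing $u$ by its averages over unit cubes gives the lower bound in (G4), with room to spare. The upper bound holds since $\tau_0^2\int|g_0(0,y)|^2(1+|y|)^2dy\lesssim\tau_0^{-1}$.

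To pass from $g_0$ to $G$ we use the inequality $|v_x-v_y|\lesssim(1+|x-y|)(v^*_x+v^*_y)$, where $v^*$ is the maximal function of the discrete gradient \cite{Haj96}. With \eqref{eq:init} and Lemma~\ref{lem:basic}(e) it gives $\|[v,G-g_0]\|_\HS^2\lesssim\lambda^{c}\tau_0^{-1}\cD(v)$. So $\sqrt\cE$ changes by $O(\lambda^{c/3})\sqrt\cW$, as in Lemma~\ref{lem:pert}(a). Finally, take $\kappa\le\min(c,1/20)/10$ and apply the reset.
\end{proof}

\section{Halving the damping}\label{sec:sweep}

Fix a good state at level $\tau$. Partition $\R^3$ into lattice cubes of integer side $R\asymp\tau^{-2}$, called \emph{tiles}. Split the tiles into eight classes, so that tiles in one class are at distance at least $R$. A \emph{sweep} treats the classes one after another, each for a time $\log2$. While the tile of an active cell $Q$ is running,
\[
d\tau_Q=-\tau_Q\,ds,\qquad\text{and $V$ receives the increment }\ (\tau_Q\pi_Q/|Q|)^{1/2}\1_Q\,d\beta'_Q(s),
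\]
where $\beta'_Q$ are independent standard Brownian motions. The kernel $r$ is frozen. The total increment is distributed as the increment of the reserve on the active cells over a time $\tau/2$. For $V=\sum g_Q\1_Q$ we write $\|V\|_*=\sup_x\sum_{Q\ni x}|g_Q|$.

\begin{proposition}\label{prop:sweep}
For each tile there is an event, which we call \emph{success}, determined by the increments in that tile and by the state at the beginning of its class. If all tiles of the earlier classes succeeded, it is overwhelming. If all tiles succeed, then after a reset we obtain a state at level $\tau/2$ which is good with margin. The changes of $G$ and $r$ are $O(\tau^{3\kappa/2})$ uniformly, and the change of $V$ has $\|\cdot\|_*\le\tau^{1/3}$.
\end{proposition}

We write $\nu_s=\theta_s\nu$, with $\frac12\le\theta_s\le1$, for the current measure, and $\nu^\run$, $\cC^\run$ for the running parts. The norms $\|\cdot\|_\nu$ and $\cW$ refer to time $0$, and so does the covariance in $T_sY=G_s(\cC\circ Y)G_s$. The form $\cE_s$ is built from $G_s$ and $\nu_s$. By It\^o's formula,
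\begin{equation}\label{eq:ito}
dG(x,y)=-\int G(x,u)G(u,y)\,dV(u)+\Upsilon(x,y)\,ds,\qquad\Upsilon=G\big(\cC^\run\circ(G-r)\big)G .
\end{equation}
Put $\Theta=|G|^2$ and $F_{xy}(u)=G(x,u)G(u,y)$. The drift of $\theta_s(x)\theta_s(y)\Theta_s(x,y)$ is
\begin{equation}\label{eq:drift}
\partial_s(\theta(x)\theta(y))\,\Theta+\theta(x)\theta(y)\big(\langle F_{xy},\cC^\run F_{xy}\rangle+2\Re\bar G\Upsilon\big).
\end{equation}
Let $\cN_s(x,y)$ be the increment of this kernel over $[0,s]$ minus the time integral of \eqref{eq:drift}. This definition makes sense for every continuous path $V$. Put $\cN(f,f')=\frac12\iint\cN(x,y)(f_x-f_y)(f'_x-f'_y)\,d\nu\,d\nu$. We call a path \emph{tame} up to a given time if, until then,
\begin{align}
&\|V_s-V_0\|_*\le\tau^{1/3},\qquad\sup|G_s-G_0|\le\tau^{3\kappa/2},\qquad\|(G_s-G_0)_c\|_{4,\nu}\le\tau^\kappa/50,\label{eq:tame1}\\
&\|T_s-T_0\|\le\tau^{2\kappa/3},\qquad\|\cN_s\|_{L^2(\nu)\to L^2(\nu)}\le\tau^{2\kappa/3},\qquad|\cN_s(v,f)|^2\le\tau^{4\kappa/3}\sigma_-\cD(v)\cW(f).\label{eq:tame2}
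\end{align}
We also allow paths on which only one tile of the current class runs. Along a tame path, Lemmas~\ref{lem:basic} and \ref{lem:spread} apply. By (G1), $|G-r|\le\tau^{3\kappa/2}$ on $\supp\cC$. As in Lemma~\ref{lem:pert}(b),
\begin{equation}\label{eq:lag}
\sup|\Upsilon|+\sup_x\|\Upsilon(x,\cdot)\|_\nu\lesssim\sup|G_s-G_0|,\qquad\|[v,\Upsilon]\|_\HS\lesssim\tau^{3\kappa/2}\cE_s(v)^{1/2}.
\end{equation}

\subsection{The Dirichlet form along a tame path}

\begin{lemma}\label{lem:kron}
Along a tame path, $\cE_s(v)\le(1+C\delta)\sigma_+\cD(v)$ and
\begin{equation}\label{eq:kron}
\cE_s(f)\ge(1-C\delta)\inf_v\Big\{\int\frac{|f-v|^2}{1+\theta_s\epsilon}\,d\nu_s+(1-\sqrt\delta)\sigma_-\cD(v)\Big\},\qquad\epsilon=\frac{\sqrt\delta}{1-\sqrt\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cA f(u)=\int\Theta(u,y)(f_u-f_y)\,d\nu_s(y)$ and $e_u=\int\Theta(u,y)(f_u-f_y)^2d\nu_s(y)$. Thus $\cE_s(f,f')=\langle\cA f,f'\rangle_{\nu_s}$. We compute the derivative of $\tilde\cE=\cE-\cN$ from \eqref{eq:drift}. The first term gives $-\int e_u\,d\nu^\run$. In the second we write
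\[
\langle F_{xy},\cC^\run F_{xy}\rangle=\int\Theta(x,u)\Theta(u,y)\,d\nu^\run(u)-\sum_{Q\text{ running}}\nu_s(Q)\Var_QF_{xy}.
\]
By Lemma~\ref{lem:basic}(c), the integral contributes $\int\big((1+O(\delta))e_u-(\cA f(u))^2\big)d\nu^\run$. The variances have a sign. So, with \eqref{eq:lag}, $\partial_s\tilde\cE(v)\lesssim\delta\,\cE(v)$, and the upper bound follows.

For the lower bound we must estimate the variances. Write $f=f^\circ+v$, nearly optimally for $\cW$, and let $v_Q$ be the value of $v$ on $Q$. If $x$ and $y$ are at distance at least $2$ from $Q$, then \eqref{eq:DG} gives
\[
\Var_QF_{xy}\lesssim\delta\av_{N_Q}\Theta(x,\cdot)\av_{N_Q}\Theta(y,\cdot).
\]
Use $(f_x-f_y)^2\le2(f_x-v_Q)^2+2(f_y-v_Q)^2$ and integrate out the other variable. For $u\in N_Q$ use $(f_x-v_Q)^2\lesssim(f_x-f_u)^2+(f^\circ_u)^2+(v_u-v_Q)^2$. The total is $O(\delta)(\cE(f)+\|f^\circ\|_\nu^2+\tau\cD(v))$. If $x$ or $y$ is within distance $2$ of $Q$, bound the variance by the second moment. Such points carry a mass $O(\tau)$ of $\Theta(u,\cdot)\nu$, so they contribute $O(\tau)(\cE(f)+\cW(f))$. The term with $\Upsilon$ is $O(\tau^\kappa)(\cE(f)\cW(f))^{1/2}$, by \eqref{eq:lag} and the upper bound. Therefore
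\begin{equation}\label{eq:riccati}
\partial_s\tilde\cE(f)=-\|\cA f\|^2_{\nu^\run}+O(\delta)\big(\cE(f)+\cW(f)\big).
\end{equation}
The same estimates show that the integral of \eqref{eq:drift} over $y$ is $\partial_s\theta(x)+O(\delta)$. By Lemma~\ref{lem:basic}(c), this gives $\int\cN_s(x,y)\,d\nu(y)=O(\delta)$. Together with \eqref{eq:tame2},
\begin{equation}\label{eq:Nsmall}
|\cN_s(f,f')|\lesssim\delta\,\cW(f)^{1/2}\cW(f')^{1/2}.
\end{equation}

Suppose that $\tilde\cE_u\ge\cW/8$ for $u\le s$. Given $f$, solve $\dot f_u=\1_\run\,\cA_uf_u$ backwards from $f_s=f$. Note that $\cW(\dot f)\le\|\dot f\|_\nu^2\lesssim\cE(f)$. By \eqref{eq:riccati} and \eqref{eq:Nsmall},
\[
\frac d{du}\tilde\cE_u(f_u)\ge\|\dot f_u\|^2_{\nu_u}-C\delta\,\tilde\cE_u(f_u).
\]
At a running point $\dot\theta=-\theta$, so Cauchy--Schwarz gives $\int_0^s|\dot f_u|^2\theta_u\,du\ge|f-f_0|^2/(\theta_s^{-1}-1)$. Apply (G4) to $f_0$ and minimize pointwise over $f_0$. The coefficient of $|f-v|^2d\nu$ becomes $(\epsilon+\theta_s^{-1})^{-1}$, which is \eqref{eq:kron}. This bound implies $\tilde\cE_s\ge\cW/3$. Since $\tilde\cE_s$ is continuous in $s$ relative to $\cW$, the assumption holds throughout.
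\end{proof}

We have $\langle f,\Theta f\rangle_{\nu_s}=(1+O(\delta))\|f\|_{\nu_s}^2-\cE_s(f)$. Hence \eqref{eq:kron} and \eqref{eq:sob} give the Nash-type inequality
\begin{equation}\label{eq:nash}
\langle f,\Theta f\rangle_{\nu_s}\lesssim\sqrt\delta\,\|f\|_\nu^2+\tau^{1/4}\|f\|_{1,\nu}^2\qquad(f\ge0).
\end{equation}

\subsection{One tile}

\begin{lemma}\label{lem:tile}
Suppose that the path is tame up to the time $s_0$ at which a class starts, with all bounds in \eqref{eq:tame1} for $G$, and in \eqref{eq:tame2}, improved by a factor $2$. Suppose also that $\sup|G_{s_0}-G_0|\lesssim\tau^{7\kappa/4}$. Run one tile of this class, and put $Y=G_s-G_{s_0}$. With overwhelming probability the path stays tame, and at all times
\[
\sup|Y|\lesssim\tau^{7\kappa/4},\qquad\|Y_c\|_{4,\nu}\lesssim\delta^{1/8}\tau^\kappa .
\]
Moreover, the increments of $T$ and $\cN$ satisfy \eqref{eq:tame2} with $\tau^{3\kappa/4}$ in place of $\tau^{2\kappa/3}$.
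\end{lemma}

\begin{proof}
Stop when the path ceases to be tame. It suffices to prove the improved bounds up to this time. The bound on $V$ follows from Gaussian tails, because the increment on a cell of generation $j$ has size $\tau^{1/2}a^{-3/2}2^{-j}$. Only cubes within distance $R$ of the tile matter, so union bounds over cubes are harmless. Each martingale below has the form $\int\!\!\int m_u\,dV(u)$. By Jensen's inequality its variance rate is at most $\int m_u^*m_u\,d\nu(u)$. We apply Lemma~\ref{lem:mart}. Its trace condition holds by (R3), Lemma~\ref{lem:basic}(e), the bound $|\av_QF_{xy}|\lesssim|Q|^{-2/3}$, and $\sum_j16^j\pi_j<\infty$.

\emph{Entries.} Let $\cM=Y-\int\Upsilon\,ds$. As an element of $L^2(c\times c')$ it has variance rate at most $\int G_c^2G_{c'}^2d\nu\lesssim\tau^{4\kappa}$. So its norm is at most $\tau^{1.9\kappa}$, for all interior $c,c'$. The operator $\sL_s-\sL_0$ acts within cells, with norm $O(\tau^{1/3})$ on $L^2(\Omega)$. Hence $\sL_0\cM(\cdot,y)$ is supported in $\Omega$ and has norm $O(\tau^{1/3})$ in $L^2$ of each unit cube. Lemma~\ref{lem:basic}(d), applied in each variable, gives $\sup|\cM|\le\tau^{7\kappa/4}$. The bound on $\sup|Y|$ follows from \eqref{eq:lag} and Gronwall's inequality.

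\emph{Fourth moments.} Apply It\^o's formula to $q=\int Y_c^4d\nu\lesssim\tau^{4\kappa}$. The second order term is $O(\langle Y_c^2,\Theta\,G_c^2\rangle_\nu)$. As $\Theta\ge0$ pointwise, we may apply \eqref{eq:nash} to $Y_c^2+G_c^2$, which bounds this term by $O(\sqrt\delta\,\tau^{4\kappa})$. The term with $\Upsilon$ is $O(q^{3/4}\tau^{3\kappa/2})$. For the martingale term use \eqref{eq:spread} with the $L^2(c)$-valued function $\Phi(y)=Y_c(y)^2\,\overline{Y(\cdot,y)}$. Its variance rate is $O(\vartheta\int Y_c^6d\nu)=O(\tau^{8.9\kappa})$. Hence $q\lesssim\sqrt\delta\,\tau^{4\kappa}$.

\emph{The operator $T$.} Its drift is $T\,\theta\1_\run T$ plus terms containing $\Upsilon$. By \eqref{eq:lag} and Schur's test, the drift has norm $O(\tau^\kappa)$. For a kernel $S$, the martingale coefficient is
\[
m_uS(x,y)=G(x,u)\,(TS)(u,y)+(TS)(x,u)\,G(u,y),
\]
where $TS=G(\cC\circ S)G$ is regarded as a kernel on $\Omega\times\Omega$. We have $(TS)(\cdot,y)=G_\nu\Phi_y$ with $\Phi_y=\hat S\,G(\cdot,y)$, and $\int\|\Phi_y\|_\nu^2d\nu(y)\lesssim\|S\|^2$. So \eqref{eq:spread} bounds the variance rate by $O(\vartheta)$. The same holds for the adjoint, since $m_u$ equals its transpose.

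\emph{The kernel $\cN$.} Up to the bounded weights $\theta$, its coefficient is $m_u(x,y)=-2\Re[G(x,u)\bar G(x,y)G(y,u)]$. For the operator norm, use \eqref{eq:spread} with $\Phi=\bar G(x,\cdot)f$ and integrate over $x$. This gives variance rate $O(\vartheta)$. For the form, put $\Phi_x(y)=\bar G(x,y)(f_x-f_y)$, so that $\int\|\Phi_x\|_\nu^2d\nu(x)\lesssim\cE_s(f)$. By symmetry $m_u(f,f')=\langle y_u,f'\rangle_\nu$, where $|y_u(x)|\lesssim|G(x,u)|\,|G_\nu\Phi_x(u)|$. By \eqref{eq:spread} and Cauchy--Schwarz,
\[
\int\|y_u\|_\nu^2\,d\nu(u)\lesssim\vartheta\,\cE_s(f),\qquad\int\|y_u\|_{1,\nu}^2\,d\nu(u)\lesssim\cE_s(f).
\]
By \eqref{eq:sob}, the square of the norm of $y_u$ dual to $\cW$ is $O(\|y_u\|_\nu^2+\tau^{1/4}\|y_u\|_{1,\nu}^2)$. By Lemma~\ref{lem:kron}, $\cE_s\lesssim\tau^{-5\sqrt\delta}\cW$. So the symmetric form $m_u$ has variance rate $O(\vartheta\tau^{-5\sqrt\delta})$ on the Hilbert space with norm $\sqrt\cW$. Restrict its first argument to the functions $v$, with norm $(\sigma_-\cD)^{1/2}\ge\sqrt\cW$. It then becomes a Hilbert--Schmidt operator, and Lemma~\ref{lem:mart} applies.
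\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sweep}]
A tile succeeds if the conclusions of Lemma~\ref{lem:tile} hold when it runs alone. Suppose that all tiles $t$ of a class succeed. Let $G$ be the Green function at the start of the class. Let $U_t$ and $G^t$ be the change of the operator and the Green function when only $t$ runs. Then
\[
\Big(\sL+\sum_tU_t\Big)\Big(G+\sum_t(G^t-G)\Big)=1+\sum_{t\ne t'}U_{t'}(G^t-G),
\]
and the last sum is negligible. So the Green function of the joint run is $G+\sum_t(G^t-G)$, up to a negligible kernel. The increments of $T$ and $\cN$ are additive in the same sense.

The increment due to $t$ is negligible unless all its arguments lie within distance $R/10$ of $t$. These neighborhoods are disjoint, so the supremum bounds and the operator norm bounds pass to the sum. For the last bound in \eqref{eq:tame2}, write $f=f^\circ+v'$. In the term of $t$, restrict $f^\circ$ to this neighborhood. Subtract from $v$ and $v'$ their means on a slightly larger cube, and multiply them by a smooth function which equals one on the neighborhood and vanishes outside that cube. This changes the term negligibly. By Poincar\'e's inequality, the energies of the localized functions sum to $O(\cD(v))$ and $O(\cD(v'))$. Cauchy--Schwarz now gives the bound for the sum over $t$.

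By induction over the eight classes, the hypotheses of Lemma~\ref{lem:tile} hold at the start of each class, and the whole sweep is tame. At its end $\nu$ and $\cC$ have been halved. So the new state has $\|G_c\|_{4,\nu}\le2^{-1/4}\cdot1.02\,\tau^\kappa$ and $\|T\|\le0.51\,\tau^{\kappa/2}$. Lemma~\ref{lem:kron} applies with $\theta_s=\frac12$. The factor $2^{\pm2\sqrt\delta}$ gained by $\sigma_\pm$ absorbs the losses, and the lower bound in (G4) holds with $1-0.7\sqrt\delta$. The reset preserves the margin.
\end{proof}

\section{Removing a defect}\label{sec:defect}

Fix a regular state at level $\tau$ with $\tau_Q\equiv\tau$. Let $\tau\asymp D^{-M/3}$, and let $\sP$ be a union of at most $K$ lattice cubes of side $D$. We use three scales,
\[
\rho_1=D^{C_1},\qquad\tau'\asymp D^{-C_2},\qquad\rho_2=D^{C_3},\qquad C_1\ll C_2\ll C_3 .
\]
The exponents depend only on $\alpha$ and $\kappa$, and they are fixed in this order by the proofs below. Exponents denoted by $C$ do not depend on $C_3$ or $M$. We then take $M$ so large that $\rho_2^{100}\le\tau^{-\gamma}$. Let $N_i$ be the union of the unit cubes within distance $\rho_i$ of $\sP$. Write $d(x)=d(x,\sP)$, and assume that
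\begin{equation}\label{eq:hyp}
\begin{gathered}
d(x,y)\ge\tfrac12|x-y|-D\quad\text{within distance $10\rho_2$ of }\sP,\\
|G(x,y)|\lesssim|x-y|^{-\kappa/2}\quad\text{for }y\in N_1\cap\Omega,\ |x-y|\ge D.
\end{gathered}
\end{equation}

We form a new state with holes $\sH\cup N_2$, and denote its data by primes. We assume that it satisfies (R2). The cells which become inactive lose their part of $\cC\circ r$. Two further changes are made.
\begin{enumerate}
\item[(i)] We subtract from $V$ a given potential supported in $N_1\setminus\sP$, of size $O(\tau'^{1/3})$. For each deactivated cell $Q\not\subset\sP$ we add $g_Q\1_Q$. The $g_Q$ are independent centered Gaussian variables of variance $s_Q\pi_Q/|Q|$, where $s_Q\in[\tau'/2,\tau']$ in $N_1$ and $s_Q\le\tau$ elsewhere.
\item[(ii)] On $\sP$ we replace the coefficients by \emph{arbitrary} given ones, subject only to boundedness of $\psi^{\pm1},F,B,V$. We add to $V$ a constant $\omega$ on $\sP$, uniformly distributed in an arbitrarily short interval.
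\end{enumerate}
Put $\fw=\1_{N_1}+\tau^{1/8}\1_{\dist(\cdot,N_2)\le2}$ and $\fg(x)=\|\fw\,G(x,\cdot)\|_{L^2(\Omega)}$.

\begin{proposition}[\bf A defect must radiate]\label{prop:defect}
With overwhelming probability, uniformly in the coefficients in (ii), $\sL'$ is invertible, the potential $\sum g_Q\1_Q$ has $\|\cdot\|_*\le\tau^{1/3}$ outside $N_1$, and
\[
|G'(x,y)-G(x,y)|\le D^C\fg(x)\fg(y)\qquad(x,y\in\Omega').
\]
\end{proposition}

\begin{proof}
Let $\sL^\flat$ be $\sL'$ without the change (ii). Call $g=(g_Q)$ \emph{admissible} if $\|\sum g_Q\1_Q\|_*$ is at most $\tau'^{1/3}$ on $N_1$ and at most $\tau^{1/3}$ elsewhere. This is an overwhelming event. For admissible $g$ we have $\sL^\flat-\sL=\fw U\fw$ with $\|U\|\lesssim\tau'^{1/3}$, and $\|\fw G\fw\|\lesssim\rho_1^3$. By a Neumann series, $\sL^\flat$ is invertible and
\begin{equation}\label{eq:flat}
|G^\flat-G|(x,y)\lesssim\tau'^{1/3}\fg(x)\fg(y),\qquad\|\fw\,G^\flat(x,\cdot)\|_2\lesssim\fg(x)\lesssim\rho_1^{3/2}\qquad(x,y\in\Omega).
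\end{equation}

The operator $\sL'$ is almost surely invertible. Indeed, a null vector vanishes on $\Omega'$, so it is a null vector of the real part of $\sL'$. It cannot vanish on $\sP$, since it would then be a null vector of $\sL^\flat$. Null vectors for different values of $\omega$ are orthogonal in $L^2(\sP)$. So only countably many values of $\omega$ have one.

All cutoffs below are functions of $d(x)$, and their shells lie in $N_1$. Put $n=\lceil\log^2(1/\tau)\rceil$. Let $\chi_{\rm in}$ and $\chi$ rise from $0$ to $1$ at $d=10$ and at $d=50n$. For $0\le i\le n$, let $\chi^i$ rise at $d=20(i+1)$ and fall at $d=100n-20i$. Let the source $f$ be either $\varphi\,\nu'$ or a point mass in $\Omega'$. Then
\begin{equation}\label{eq:scat}
G'f=\chi_{\rm in}G^\flat f+u,\qquad u=-G'b_{\chi_{\rm in}}(G^\flat f),\qquad\chi u=G^\flat b_\chi(u).
\end{equation}
On $\Omega'$ the scattered wave $u$ equals $(G'-G^\flat)f$. Let $I=\|G^\flat f\|_{L^2(S(\chi_{\rm in}))}$ be the size of the incoming wave. We fix the exponent required in the definition of an overwhelming event. The integer $k$ below depends on it.

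\emph{Step 1: a polynomial bound.} We claim that, outside an event of the required small probability, $\|u\|_{L^2(S(\chi^0))}\le\tau^{-k}I$ for all $f$. This is a spectral averaging estimate in the spirit of \cite{AENSS06}. Let $A$ be the union of the cells of generation $0$ which meet the $6$-neighborhood of $S=S(\chi_{\rm in})\cup S(\chi^0)$. The potential in (i) contains a term $t\1_A$, where $t$ is Gaussian, is independent of the rest, and has density at most $1/\tau$.

For real $\varphi\in L^2(A)$, the function $t\mapsto\langle\varphi,G'\varphi\rangle$ is analytic for $\Im t<0$. There it has nonnegative imaginary part and modulus at most $\|\varphi\|^2/|\Im t|$. So it is the Cauchy transform of a measure of mass at most $\|\varphi\|^2$. By the weak $L^1$ inequality for Cauchy transforms and polarization, $\E|\langle\varphi,G'\varphi'\rangle|^{1/2}\lesssim\tau^{-1/2}$ for real $\varphi,\varphi'$ of norm $O(1)$.

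Caccioppoli's inequality, interpolation and the standard iteration over radii give, for balls $B_1\subset B_2$ in $A$,
\[
\|w\|_{L^2(B_1)}\lesssim\|\sL'w\|_{L^2(B_2)}+\sum_{j\in\Z^3}(1+|j|)^{-10}|\langle\varphi_j,w\rangle| .
\]
Here $\psi\varphi_j$ runs over a real Fourier basis multiplied by a bump function. Apply this in both variables of $G'$, and use $\sum_j(1+|j|)^{-5}<\infty$. By Markov's inequality, the norm of $G'$ on $L^2$ of the $1$-neighborhood of $S$ is at most $\tau^{1-k}$ with the required probability, if $k$ is large. The claim follows from \eqref{eq:scat} and \eqref{eq:comm}.

\emph{Step 2: the emitted waves have small dimension.} We iterate Caccioppoli's inequality, as in \cite{BH03}. Call $g_Q$ \emph{outer} if $Q\subset N_1$ and $d>100n+20$ on $Q$. Let $G^\circ$ be $G^\flat$ with the outer variables set to zero. Consider functions $u$ which solve $\sL^\flat u=0$ in $\{15<d<100n+10\}$. For these, $\chi^iu=G^\circ b_{\chi^i}(u)$. Hence
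\[
\|u\|_{L^2(S(\chi^{i+1}))}\le D^C\|b_{\chi^i}(u)\|_{H^{-1}} .
\]
Suppose that $\tilde u$ has mean zero on each cube of a grid of side $D^{-C'}$ near $\supp\nabla\chi^i$. By the inequalities of Poincar\'e and Caccioppoli, $\|b_{\chi^i}(u)\|_{H^{-1}}\lesssim D^{-C'}\|u\|_{L^2(S(\chi^i))}$. Take $C'>C$ and impose these conditions for every $i\le n$. On the resulting subspace, which has codimension at most $D^C$, we get $\|b_\chi(u)\|_{H^{-1}}\le2^{-n}\|u\|_{L^2(S(\chi^0))}$.

So there is a space $\cB$ of sources supported near $\supp\nabla\chi$, with $\dim\cB\le D^C$, such that
\begin{equation}\label{eq:approx}
\dist_{H^{-1}}(b_\chi(u),\cB)\le2^{-n}\|u\|_{L^2(S(\chi^0))},\qquad\|b_\chi(u)\|_{H^{-1}}\le D^C\|u\|_{L^2(S(\chi^0))}.
\end{equation}
This space does not depend on the outer variables. We condition on all the other variables.

\emph{Step 3: a small ball estimate.} Choose an integer $m=D^C\ge D\dim\cB$, and put $\ell=m^{4/\kappa}$. For $1\le l\le4m+1$ let $S_l$ be the shell of the cutoff which rises at $d=l\ell$. We take $C_1$ so large that these shells lie in $N_1$. For $b\in\cB$ put $u_b=G^\flat b$ and $n_l=\|u_b\|_{L^2(S_l)}$. We claim that, for a suitable $\cK=D^C$, with probability at least $1-e^{-m/2}$ either $g$ is not admissible or
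\begin{equation}\label{eq:rad}
\min_ln_l\lesssim\cK\big(\|u_b\|_{\nu'}+\tau^{k+5}\|b\|_{H^{-1}}\big)\qquad\text{for all }b\in\cB .
\end{equation}
The maps from $b$ to the restrictions of $u_b$ to $S_l$ and to $L^2(\nu')$ have norms at most $1/\tau$. The unit sphere of $\cB$ has a $\tau^{k+7}$-net of cardinality at most $e^{m/2}$. It is therefore enough to obtain the probability $1-e^{-m}$ for one unit vector $b$.

Suppose that $g$ is admissible and that \eqref{eq:rad} fails for $b$. Then there is a power of two $F_0\in[\tau^{k+5},1/\tau]$ such that $\|u_b\|_{\nu'}\le F_0$ and $n_l\ge\cK F_0$ for all $l$. By \eqref{eq:comm} and \eqref{eq:DG}, the supremum and the H\"older norm of $\tilde u_b$ near $S_{l+1}$ are at most $Pn_l$, where $P=\rho_1^{10}$. In particular $n_{l+1}\le P^2n_l$. All $n_l$ lie in $[\tau^{k+5},1/\tau]$ and $m\gg\log(1/\tau)$. So at least $m$ indices satisfy $n_{l+1}\ge P^{-2}n_l$.

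For each such index, take a point $x_Q\in S_{l+1}$ where $|u_b|$ is nearly maximal. Let $Q$ be the cell containing it, in one fixed generation whose side is about $P^{-5/\alpha}$. Then
\begin{equation}\label{eq:cells}
|u_b(x_Q)|\ge\cK F_0/P^C,\qquad|u_b-u_b(x_Q)|\le\tfrac1{10}|u_b(x_Q)|\quad\text{on }Q.
\end{equation}
We obtain a family $\mathcal Y$ of $m$ cells, at mutual distances at least $\ell/2$. There are at most $P^{Cm}$ possible families.

Fix $\mathcal Y$, $F_0$ and all the variables except $(g_Q)_{Q\in\mathcal Y}$. Let $g$ and $\hat g$ be two admissible choices for which \eqref{eq:cells} and $\|u_b\|_{\nu'}\le F_0$ hold. The resolvent identity gives
\[
\hat u_b-u_b=\hat G^\flat s,\qquad s=\sum_{Q\in\mathcal Y}(g_Q-\hat g_Q)\1_Qu_b .
\]
By the Ward identity, $\langle s,\Im\hat G^\flat s\rangle\lesssim\|\hat G^\flat s\|_{\nu'}^2\le4F_0^2$. On the other hand, $\Im\hat G^\flat=p+O(\delta)$ on each $Q\times Q$. Between different cells of $\mathcal Y$ it is $o(1/m)$, by \eqref{eq:hyp} and \eqref{eq:flat}, if $C_2$ is large. With \eqref{eq:cells},
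\[
\langle s,\Im\hat G^\flat s\rangle\gtrsim\sum_{Q\in\mathcal Y}|g_Q-\hat g_Q|^2|u_b(x_Q)|^2|Q|^2 .
\]
So these choices form a set of diameter at most $P^C/\cK$ in the maximum norm. Each $g_Q$ has density at most $P^C/\sqrt{\tau'}$. Summing over $\mathcal Y$ and $F_0$, the probability of failure is $O(\log(1/\tau))\,(P^C/(\cK\sqrt{\tau'}))^m$. This is at most $e^{-m}$ for $\cK=P^C/\tau'$, with $C$ large.

\emph{Step 4: conservation of flux.} By Step 1, \eqref{eq:approx} and \eqref{eq:rad}, the scattered wave satisfies $\min_l\|u\|_{L^2(S_l)}\lesssim\cK(\|u\|_{\nu'}+I)$. Apply \eqref{eq:comm} with the cutoff of the best shell, and use \eqref{eq:flat}. For $x\in\Omega'$ this gives
\begin{equation}\label{eq:far}
|u(x)|\lesssim\cK\,\fg(x)\big(\|u\|_{\nu'}+I\big).
\end{equation}
First take $f=\varphi\,\nu'$. Lemma~\ref{lem:basic}(b) applies to both $\sL'$ and $\sL^\flat$, whatever the coefficients in the holes. So $\|u\|_{\nu'}\lesssim\|\varphi\|_{\nu'}$, and also $I\le D^C\|\varphi\|_{\nu'}$. Hence $\|(G'-G^\flat)(x,\cdot)\|_{\nu'}\le D^C\fg(x)$. Now let $f$ be the point mass at $y$. By symmetry of the kernels, $\|u\|_{\nu'}\le D^C\fg(y)$, and $I\lesssim\fg(y)$. So \eqref{eq:far} and \eqref{eq:flat} prove the proposition.
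\end{proof}

\begin{proposition}\label{prop:cleanup}
Start from a state which is good with margin and satisfies (R2) with $h\le D$. Let $\sP_1,\sP_2,\dots$ be finitely many sets as above, which satisfy \eqref{eq:hyp}. Suppose that they have diameter $O(\tau^{-2})$ and mutual distances at least $100\tau^{-2}$. Treat them one after another, and keep a change only if the conclusion of Proposition~\ref{prop:defect} holds. Suppose that (R2) holds throughout. Then a change of $r$ makes the final state good. The total changes of $G$ and $r$ on $\Omega'$ are $O(1/D)$ uniformly.
\end{proposition}

\begin{proof}
Each change affects $G$ negligibly near the other sets. So Proposition~\ref{prop:defect} applies each time, and the effects live in disjoint regions. It is enough to estimate one of them. We have $|G'-G|\le\fd\otimes\fd$ with $\fd=D^C\fg$. The following bounds hold on $\Omega'$, by \eqref{eq:hyp}, Lemma~\ref{lem:basic}(c) and the proof of Lemma~\ref{lem:spread} respectively:
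\[
\sup\fd\le D^C\rho_2^{-\kappa/2},\qquad\|\fd\|_{\nu'}\le D^C,\qquad\|\fd\|_{4,\nu'}\le D^C\tau^\kappa .
\]
(The second part of $\fw$ contributes $O(D^C\tau^{1/8}\rho_2^{3/2})$ to each.) Choose $C_3$ so large that $\rho_2^{-\kappa/2}$ beats all these powers of $D$. Then $\|G_c\|_{4,\nu'}$ changes by $O(\tau^\kappa/D)$. The change of $T$ has Hilbert--Schmidt norm $O(\|\fd\|_{4,\nu'}^2)\le\tau^\kappa$. Deleting cells does not increase $\|G_c\|_{4,\nu}$, $\|T\|$ or $\cE(v)$.

Enclose $\sP_i$, with a margin $\tau^{-2}$, in a cube. These cubes have bounded overlap. Let $\bar v$ be the mean and $\cD_i(v)$ the energy of $v$ in this cube. The Sobolev inequality there reads $\|v-\bar v\|^2_{\ell^6}\lesssim\cD_i(v)$. As in \eqref{eq:sob},
\[
\|[v,G'-G]\|_\HS^2\lesssim\|\fd\|_{\nu'}^2\int\fd^2|v-\bar v|^2d\nu'\lesssim D^C\tau^{1/3}\cD_i(v).
\]
The rows of $G'-G$ have norm $O(1/D)$. So replacing $G$ by $G'$ on $X'$ changes $\sqrt\cE$ by $o(1)\sqrt{\cW'}$, as $\lambda\to0$.

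Next we account for the deleted cells. Given $f=f^\circ+v$ on $X'$, nearly optimal for $\cW'$, extend it by $v$ to $X$. The extension has $\cW\ge\cW'(f)$. The pairs of points involving a deleted cell contribute $O(\tau\rho_2^3)(\|f^\circ\|_{\nu'}^2+\cD(v))=o(1)\cW'(f)$ to its energy $\cE$. So (G4) loses only $o(1)$ in relative terms.

Finally, add $G'-G$ to $r$. By \eqref{eq:spread0}, Lemma~\ref{lem:pert}(b) applies with $\mu^2\le D^C\vartheta\le\tau^{7\kappa/4}$ and $\epsilon\le1/D$. Since $\delta$ is chosen after $M$, we have $\epsilon^2(\sigma_+/\sigma_-)^{1/2}=o(1)$. All the resulting changes fit within the margin. Afterwards $|G-r|\lesssim\mu^2$ on $\supp\cC'$, and the reset completes the proof.
\end{proof}

\section{The multiscale construction}\label{sec:multi}

Fix $J\ge1$. Put $n_j=\lceil(M^j-1)\log_2\lambda^{-2}\rceil$ and
\[
\tau_0=\frac{\lambda^2}{1-2^{-n_J}},\qquad\tau_n=2^{-n}\tau_0,\qquad t_j=\tau_{n_j},\qquad\eta=t_J .
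\]
Then $t_{j+1}\asymp t_j^M$ and $\tau_0-\eta=\lambda^2$. Let $D_j\in[t_j^{-3},2t_j^{-3})$ be a power of two. A \emph{$j$-block} is a cube of the grid $D_j\Z^3$. Let $\Lambda^+=[-4D_J,4D_J]^3$.

\begin{proposition}\label{prop:multi}
For each $E\in[1,2]$, with probability at least $1-\eta$, there is a good state at level $\eta$ with the following properties. On $\Lambda^+$ its coefficients are those of $H_\lambda$ in Proposition~\ref{prop:gauge}(ii), except for a potential $\omega$ with $|\omega|\le\eta^2$. At least three quarters of the unit cubes of $[-D_J,D_J]^3$ are interior.
\end{proposition}

\begin{proof}
\emph{The construction.} For each $j$ we produce a good state at level $t_j$ and a set of \emph{pending} $j$-blocks. Outside the pending blocks, the following will hold. The background is the true one. On an inactive cell, $V$ contains the true reserve up to the final time $\lambda^2$. On an active cell it contains the true reserve up to time $\tau_0-t_j$, and the later increments have not been examined.

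A $0$-block is pending if it is unsound or lies outside $[-100D_J,100D_J]^3$. Proposition~\ref{prop:initial} gives the state at level $t_0$. To pass from $j$ to $j+1$, put $D=D_j$ and $R=100t_{j+1}^{-2}$. Choose $\tau'$ of Section~\ref{sec:defect} among the levels $\tau_n$.

Perform sweeps from level $t_j$ down to level $t_{j+1}$. In the sweep from $\tau_n$, a cell normally uses the time-changed increments of $\beta_Q$ on $[\tau_0-\tau_n,\tau_0-\tau_{n+1}]$. It uses an independent auxiliary copy instead if it lies in a pending block. From level $\tau'$ on, it also does so if its unit cube is within distance $\rho_1$ of a pending block. If a tile does not succeed, we say that it \emph{fails}, and we replace its increments by a sample conditioned on success. By Proposition~\ref{prop:sweep} all the states are good with margin.

At level $t_{j+1}$, join pending $j$-blocks at distance at most $R$, and call the connected components \emph{groups}. Consider a group $\sP$ with at most $K$ blocks, and with no tile within distance $R$ that failed in these sweeps. We try to remove it as in Section~\ref{sec:defect}. In (i) we subtract the auxiliary noise inserted on $N_1\setminus\sP$, and the $g_Q$ are the unused true increments. In (ii) we insert the true coefficients, and take $|\omega|\le2^{-j-1}\eta^2$. If the conclusion of Proposition~\ref{prop:defect} does not hold, the attempt \emph{fails} and is discarded. There are finitely many attempts. A $(j+1)$-block is declared pending if it is within distance $R$ of a failed tile or of a group which was not removed. This restores the properties listed above. Proposition~\ref{prop:cleanup} gives a good state, once we check (R2) and \eqref{eq:hyp}.

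\emph{Geometry.} Suppose that $d(x,y)\ge c_j|x-y|-h_j$ before the removals, starting from $c_0=h_0=1$. A ball of radius $R/4$ meets the new holes of at most one group. Their $20$-neighborhood is a union of at most $K$ sets of diameter at most $10\rho_2$. Cut a path at its successive exits from balls of radius $R/4$. On each piece the new holes save at most $10K\rho_2$. So the inequality holds afterwards with
\[
h_{j+1}=h_j+10K\rho_2,\qquad c_{j+1}=c_j-4h_{j+1}/R .
\]
Thus $c_j\ge\frac12$ and $h_j\le t_j^{-\gamma}\le D_j$ for all $j$. This gives (R2) and the first part of \eqref{eq:hyp}. The new holes and their neighborhoods occupy a fraction $O(\rho_2^3/R^3)$ of $[-D_J,D_J]^3$. These fractions have a small sum.

For the second part of \eqref{eq:hyp}, let $|x-y|\ge D$. Take the last $n\in[n_j,n_{j+1}]$ with $\tau_n^{-3}\le|x-y|$. At level $\tau_n$ the value $G(x,y)$ is negligible. If there are later sweeps before the removals, they change it by $O(\tau_n^{3\kappa/2})=O(|x-y|^{-\kappa/2})$ in total.

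\emph{Probability.} Put $p_j=D_j^{-4M}$. Consider $j$-blocks inside $[-L_j,L_j]^3$, where $L_j=100D_J-3\sum_{i\le j}D_i$. We claim that any $n$ of them, at mutual distances at least $10D_j$, are all pending with probability at most $p_j^n$. For $j=0$ this follows from independence.

Suppose that a $(j+1)$-block is pending. Then, within distance $D_{j+1}$ of it, one of two things happened. Either a tile or an attempt failed in this stage, or there are more than $K$ pending $j$-blocks. In the second case $5M$ of them are at mutual distances at least $10D_j$, by the choice of $K$. By induction, the probability that the second case occurs for $n'$ given separated blocks is at most $(CD_j^{3M}p_j)^{5Mn'}\le(p_{j+1}/2)^{n'}$.

The second case is decided before the stage begins. Given the past, each tile or attempt fails with probability smaller than any power of $t_{j+1}$. Simultaneous tiles are conditionally independent. The number of trials near a block is polynomial in $D_{j+1}$. So, given the past, the first case occurs for $n''$ separated blocks with probability at most $(p_{j+1}/2)^{n''}$. Summing over the assignments of the two cases proves the claim.

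Hence $\Lambda^+$ contains no pending $J$-block with probability at least $1-8^3p_J\ge1-\eta$. At level $\eta$ the reserve has been inserted up to time $\tau_0-\eta=\lambda^2$.
\end{proof}

\section{Extended states: Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix a small $\lambda$. In this section constants may depend on $\lambda$, but not on $J$ or $E$. For a unit cube $c$, let $f_c$ be the indicator of the cell of generation $0$ at its lowest corner. Put
\[
u_c=(H_\lambda-E-i\eta)^{-1}f_c,\qquad I_c(E,\eta)=\Im\langle f_c,u_c\rangle=\eta\|u_c\|_2^2 .
\]
Let $n(E,s)$ be the number of Dirichlet eigenvalues of $H_\lambda$ on $\Lambda^+$ in $[E-s,E+s]$.

Take the state of Proposition~\ref{prop:multi}. On $\Lambda^+$ it has $\sL=H_\lambda-E+\omega-\cC\circ r$. By (R1),
\begin{equation}\label{eq:sigma}
\|(\cC\circ r)w\|_2^2\lesssim\eta^2\int_\Omega\varrho^8|w|^2\lesssim\eta\|w\|_\nu^2\le\eta^2\|w\|_2^2 .
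\end{equation}
Let $\chi$ be a cutoff equal to one on $[-3D_J,3D_J]^3$ and supported well inside $\Lambda^+$. Let $P$ be the restriction to the cells in $[-2D_J,2D_J]^3$. Define $\mathsf B=PG\chi:L^2(\R^3)\to L^2(\nu)$. We have no bound on $\mathsf B$, because the holes may resonate. The next lemma limits the number of directions in which it is large.

\begin{lemma}\label{lem:rank}
Fix $A\ge1$ and let $J$ be large. The spectral projection $\Pi$ of $\mathsf B\mathsf B^*$ on $[A^2/\eta,\infty)$ has rank at most $n(E,C\eta/A)$.
\end{lemma}

\begin{proof}
For $\varphi$ in the range of $\Pi$, put $w=\overline{\mathsf B^*\varphi}=\chi G(\bar\varphi\,\nu)$. Then $\|w\|_2\ge A\eta^{-1/2}\|\varphi\|_\nu$, and $w$ lies in the Dirichlet form domain. By \eqref{eq:comm}, $(H_\lambda-E)w=f+b$. Here $b$ is negligible and supported in $S(\chi)$. By \eqref{eq:sigma} and Lemma~\ref{lem:basic}(b),
\[
\|f\|_2\lesssim\eta^{1/2}\|\varphi\|_\nu+\eta^2\|w\|_2\lesssim(\eta/A)\|w\|_2 .
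\]
Suppose that $w\neq0$ is orthogonal to the eigenfunctions counted by $n(E,s)$, where $s=C\eta/A$. Solve $(H_\lambda-E)y=w$ with Dirichlet conditions and $\|y\|_2\le\|w\|_2/s$. Then $\|w\|_2^2=\langle y,f\rangle+\langle y,b\rangle$. The last term is negligible by \eqref{eq:DG}. For large $C$ the right side is at most $\frac12\|w\|_2^2$, which is a contradiction. So the range of $\Pi$ maps injectively into the span of these eigenfunctions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ be an interior cube in $\Lambda=[-D_J,D_J]^3$. By the Ward identity, (R3) and Lemma~\ref{lem:basic}(e), $\|PGf_c\|_\nu^2\ge c_0$ for a constant $c_0>0$. Apply \eqref{eq:comm} to $\chi u_c$. Up to a negligible term,
\[
PGf_c=Pu_c-\mathsf B\,(i\eta+\omega-\cC\circ r)u_c .
\]
We have $\|Pu_c\|_\nu^2\le I_c$. By \eqref{eq:sigma}, the argument of $\mathsf B$ has squared norm $O(\eta I_c)$. Hence $\|(1-\Pi)PGf_c\|_\nu^2\lesssim A^2I_c+\eta^{10}$. For a small constant $c_1$, every such cube with $I_c\le c_1/A^2$ therefore satisfies $\|\Pi PGf_c\|_\nu^2\ge c_0/2$.

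The $f_c$ are orthogonal. By Lemma~\ref{lem:basic}(b), $G$ maps $L^2$ of the interior cubes to $L^2(\nu)$ with norm $O(\eta^{-1/2})$. So $\sum_c\|\Pi PGf_c\|_\nu^2\lesssim\eta^{-1}\operatorname{rank}\Pi$. By Lemma~\ref{lem:rank},
\[
\#\{c\subset\Lambda\text{ interior}:I_c\le c_1/A^2\}\lesssim\eta^{-1}n(E,C\eta/A).
\]
Let $\phi_{A,J}(E)$ be the probability that $n(E,C\eta/A)>A^{-1/2}\eta|\Lambda|$. Take $A$ large, take expectations, and use stationarity. For the unit cube $0$ at the origin we get
\begin{equation}\label{eq:half}
\P\big(I_0(E,\eta)\le c_1/A^2\big)\le\tfrac12+\eta+\phi_{A,J}(E).
\end{equation}
The integral of $n(E,s)$ over $E\in[1,2]$ is at most $2s$ times the number of eigenvalues below $3$. By (K2) and Markov's inequality, $\limsup_J\int_1^2\phi_{A,J}(E)\,dE\lesssim A^{-1/2}$.

For almost every $E$, the limits $I_c(E,0+)$ almost surely exist and are finite. Let $J\to\infty$ in \eqref{eq:half}, so that $\eta\to0$, and use Fatou's lemma. Then let $A\to\infty$. We find that $\P(I_0(E,0+)=0)\le\frac12$ for almost every $E\in[1,2]$. The family $(I_c(E,0+))_c$ is stationary and ergodic. So almost surely one of its members is positive. By Fubini's theorem, the conclusion of the theorem holds for $H_\lambda$ and almost every $E\in[1,2]$.

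This is true for every small $\lambda$. By (K1) it transfers to $H$ on the interval $\lambda^{-4}[1,2]+c_2\log\lambda^{-2}$. Countably many such intervals cover a half-line $[E_*,\infty)$. Finally, the limit in the theorem is $\pi$ times the density of the absolutely continuous part of the spectral measure of $\1_Q$. This gives $[E_*,\infty)\subset\sigma_{\rm ac}(H)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:escape}]
Take $\varphi\ne0$ in the absolutely continuous subspace, with compact spectral support in the given interval. It is orthogonal to all eigenfunctions, and $e^{-itH}\varphi\to0$ weakly. The operator $\1_K(H-i)^{-1}$ is compact, by Proposition~\ref{prop:gauge}(ii), Caccioppoli's inequality and Rellich's theorem. Apply it to $e^{-itH}(H-i)\varphi$.
\end{proof}

\appendix
\section{An operator martingale inequality}

The following is a standard form of the noncommutative Khintchine inequality; see \cite{Tro15} for background. It includes scalar and Hilbert space valued martingales as special cases.

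\begin{lemma}\label{lem:mart}
Let $\cM_s=\sum_i\int_0^sA_i\,d\beta_i$, $s\le1$, where the $A_i$ are predictable operators between Hilbert spaces. Suppose that $\sum A_i^*A_i$ and $\sum A_iA_i^*$ have norm at most $\sigma^2$, and that $\sum\|A_i\|_\HS^2\le\sigma^2\tau^{-C}$. Then $\sup_s\|\cM_s\|\le\sigma\log^2(1/\tau)$ with overwhelming probability. The same bound holds for a sum of independent centered operators $A_i$ which satisfy these conditions almost surely.
\end{lemma}

\begin{proof}
After passing to $2\times2$ block operators we may assume that the $A_i$ are self-adjoint. Put $S=\sum A_i^2$. We have $\tr(\cM^kA\cM^{2q-2-k}A)\le\tr(\cM^{2q-2}A^2)$. So, by It\^o's formula and H\"older's inequality, $y=\E\tr\cM^{2q}$ satisfies
\[
y'\le2q^2y^{1-1/q}\sup(\tr S^q)^{1/q}.
\]
Hence $y\le2(2q)^q\sigma^{2q}\tau^{-C}$. Take $q=\lceil\log(1/\tau)\rceil$ and use Doob's inequality. For independent sums, symmetrize with Gaussian multipliers and apply this moment bound conditionally.
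\end{proof}

\end{document}
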